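\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\title[Log Fano contractions in large characteristic]{Separable rational connectedness and vanishing for log Fano contractions in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 14F17, 14G17, 14J45, 14M22.}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fz}{\mathfrak{z}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
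\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\CH}{CH}

\begin{document}

\begin{abstract}
We show that the geometric generic fibre of a klt log Fano contraction is integral and separably rationally connected once the characteristic is large in terms of the dimension of the total space. This is unconditional in relative dimension at most four. In higher relative dimension it assumes log resolution, and nothing else. We deduce the vanishing of higher direct images of the structure sheaf when source and target have rational singularities, the vanishing of $H^1(X,\MO_X)$ for varieties of Fano type, and the existence of sections over curves.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic $0$, a log Fano contraction $f\colon X\to Z$ satisfies $R^if_*\MO_X=0$ for $i>0$, and its general fibre is rationally connected \cite{Zha06,HM07}. In characteristic $p$ the useful form of the second property is separable rational connectedness, and both properties can fail. For every $p$ there are mildly singular Fano varieties which are not separably uniruled \cite[V.5]{Kol96}. For $p=2$ there is even a smooth Fano fourfold with $H^1(X,\MO_X)\neq0$ and no free rational curve \cite{WW26}.

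One expects these pathologies to disappear when $p$ is large compared with the dimension. For threefolds, Bernasconi proved the vanishing when $p>5$ and $\dim Z\geq1$ \cite{Ber20} (see also \cite{BK23}). The case $\dim Z=0$, $p\gg0$ is due to Jiang \cite{Jia26}, whose proof uses boundedness theorems first obtained by J.~Liu. Fibres of dimension two are treated in \cite{PW22,BT22}. Rational \emph{chain} connectedness is known for log Fano threefolds when $p>5$ \cite{GNT19} and for globally $F$-regular varieties \cite{JLR26}. The results on klt pairs all rest on the minimal model program in dimension at most three.

Here we treat arbitrary dimension, without the minimal model program in characteristic $p$. We write $(\mathrm R_m)$ for the existence of log resolutions in dimension at most $m$ (see Subsection \ref{ss-not}). It is known for $m\leq3$.

\begin{thm}\label{t-main}
For every $n$ there is an integer $p_0(n)$ with the following property. Let $f\colon X\to Z$ be a projective contraction of normal quasi-projective varieties over an algebraically closed field $k$ of characteristic $p>p_0(n)$, with $\dim X\leq n$. Assume that
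\begin{enumerate}
\item $(X,\Delta)$ is klt for an effective $\Q$-divisor $\Delta$;
\item $-(K_X+\Delta)$ is nef and big over $Z$;
\item $\dim X-\dim Z\leq4$, or $(\mathrm R_m)$ holds for $m=\dim X-\dim Z-1$.
\end{enumerate}
Then the geometric generic fibre of $f$ is integral and separably rationally connected.
\end{thm}

No bound is imposed on the singularities or on the coefficients of $\Delta$, so the fibres do not form a bounded family. The first application carries the vanishing theorem of \cite{Ber20} to higher dimension.

\begin{thm}\label{t-van}
In the situation of Theorem \ref{t-main}, let $\pi\colon\widetilde X\to X$ and $\rho\colon\widetilde Z\to Z$ be projective resolutions. For each $i>0$,
\[R^i(f\pi)_*\MO_{\widetilde X}=0\quad\Longleftrightarrow\quad R^i\rho_*\MO_{\widetilde Z}=0.\]
In particular, $\mathbf Rf_*\MO_X=\MO_Z$ if $X$ and $Z$ have rational singularities, and $H^i(\widetilde X,\MO_{\widetilde X})=0$ for all $i>0$ if $Z$ is a point.
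\end{thm}

The next two applications need no rationality assumption.

\begin{cor}\label{c-app}
In the situation of Theorem \ref{t-main}:
\begin{enumerate}
\item if $Z$ is a curve, then $f$ has a section;
\item if $Z$ is a point, then $H^1(X,\MO_X)=0$, and if moreover $\dim X\geq2$, then $H^1(X,A^{-1})=0$ for every ample line bundle $A$.
\end{enumerate}
\end{cor}

The constant $p_0(n)$ is not effective. We do not show that klt singularities are rational in large characteristic, nor do we settle the question in \cite{Ber20} of whether $Z$ is klt.

The proof has two parts. In Section \ref{s-bdd} we study graded algebras which are stable under the trace of Frobenius. When the canonical class is negative on such an algebra, we extract a fibration with \emph{bounded} rationally connected fibres. This can be repeated on the base until its canonical divisor becomes pseudo-effective. In Section \ref{s-psef} we show that this never happens. In characteristic $0$ one would use semipositivity, but its analogues in \cite{Pat14,Eji19} require an $F$-pure geometric generic fibre. Instead we restrict repeatedly to log canonical places which are separable over the base. The bounded fibres guarantee that such places exist.

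Several ideas are borrowed. Our algebras are a Frobenius analogue of Shokurov's saturated algebras \cite{Sho03}. Proposition \ref{p-fib} uses the differentiation argument of \cite{EKL95} and the base loci of \cite{AI20}. Jets and global generation are obtained from the trace as in \cite{MS14,Kee08}, and the iteration in Proposition \ref{p-uni} is modelled on \cite{Siu98}. Theorem \ref{t-van} is deduced by the method of \cite{BS83,CR11} (compare \cite{BRS22}).

\section{Preliminaries}

\subsection{Notation}\label{ss-not}
The field $k$ is algebraically closed of characteristic $p$, and $q$ is a power of $p$. A \emph{function field} is a finitely generated extension of $k$, and its dimension is its transcendence degree over $k$. For subspaces $V,W$ of a function field, $VW$ is the span of the products. We regard $H^0(Y,D)$ as a subspace of the function field of $Y$. We say that $Y$ has \emph{rational singularities} if $\mathbf R\pi_*\MO_{\widetilde Y}=\MO_Y$ for some projective resolution $\pi$. A Weil divisor $D$ is \emph{pseudo-effective} if $D+H$ is big for every ample $\Q$-divisor $H$.

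Statement $(\mathrm R_m)$ is the following. Given a projective variety of dimension at most $m$ over a function field, and a proper closed subset, there is a proper birational morphism from a regular variety such that the exceptional locus and the preimage of the subset together form an snc divisor. It holds for $m\leq3$ by \cite{CP19,CJS20}. The cases used in Theorem \ref{t-main} follow from log resolution over $k$ in dimension at most $n$.

Divisorial valuations $u$ have value group $\Z$, valuation ring $\MO_u$ and residue field $\kappa(u)$. For a finite-dimensional space $W$ we put $u(W)=\min_{w\in W}u(w)$. For a rational top form $\sigma$ over $k$, we write $u(\sigma)$ for its order of vanishing \emph{plus one}.

Let $k_0\subset L\subset K$ be function fields, and let $Y$ be a normal model of $K$ over a function field containing $k_0$. Then $L/k_0$ has a normal projective model on which every prime divisor of $Y$ has a centre of codimension at most one. Indeed, on any given model only finitely many divisors violate this, by generic flatness. Their restrictions to $L$ are divisorial and can be extracted. We call such a model \emph{adapted} to $Y$.

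\subsection{Trace maps}
Let $K$ be finitely generated of dimension $n$ over a perfect field, and let $\sigma\neq0$ be a top form. The iterated Cartier operator sends $s\sigma$ to $\psi_q(s)\sigma$. The map $\psi_q\colon K\to K$ is additive and surjective, and $\psi_q(t^qs)=t\psi_q(s)$. Explicitly, let $x_1,\dots,x_n$ be a separating basis and $\sigma=\theta\,dx$. Then
\[\theta s=\sum_{0\leq I\leq q-1}c_I^qx^I\quad\Longrightarrow\quad\psi_q(s)=\theta^{-1}c_{(q-1,\dots,q-1)}.\]
On a normal model $Y$ with $K_Y=\dv\sigma$, it maps $\MO_Y(K_Y+qD)$ to $\MO_Y(K_Y+D)$.

Let $u$ be a divisorial valuation with uniformiser $\pi$, and put $b=u(\sigma)$. Computing in coordinates at $u$ gives two formulas. First, if $\theta^{-1}\sigma$ generates the top forms at $u$, and the $g_i$ generate $\MO_u$ as an $\MO_u^q$-module, then
\begin{equation}\label{e-floor}
\min_i u(\psi_q(g_is))=\lfloor u(\theta s)/q\rfloor-u(\theta).
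\end{equation}
Second, equip $\kappa(u)$ with the residue of $\pi^{-b}\sigma$. Then, for $s\in\MO_u$,
\begin{equation}\label{e-res}
\psi_q(\pi^{qi-b}s)=\pi^{i-b}s',\qquad s'\in\MO_u,\qquad\overline{s'}=\psi_q(\overline s).
\end{equation}

Now let $K/L$ be a separable extension of function fields, and let $z$ be a separating basis of $L$. The form $\sigma/dz$ defines a trace $\widetilde\psi_q$ on $K\otimes_LL^{\rm perf}$ over the perfect closure $L^{\rm perf}$. The \emph{relative trace} is
\begin{equation}\label{e-rel}
\Psi_q(s):=\widetilde\psi_q(s)^q=\sum_{0\leq I\leq q-1}\psi_q(sz^{q-1-I})^qz^I.
\end{equation}
It is a nonzero $K^qL$-linear map $K\to K$. Replacing $dz$ by $J\,dz$ multiplies it by $J^{q-1}$.

\subsection{Trace algebras}
\begin{definition}
Let $K$ be a function field of positive dimension with a top form $\sigma\neq 0$. A \emph{trace algebra} consists of a lattice $\Lambda$, an element $a\in\Lambda$ and $k$-subspaces $S_d\subset K$ for $d\in\Lambda$, such that
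\begin{enumerate}
\item $1\in S_0$ and $S_dS_e\subset S_{d+e}$;
\item the $d$ with $S_d\neq0$ generate $\Lambda$, and every element of $K$ is a ratio of two elements of some $S_d$;
\item $\psi_q(S_{qd-a})\subset S_{d-a}$ for all $d$ and $q$.
\end{enumerate}
\end{definition}

The basic example is $S_d=H^0(Y,d)$, for a lattice of Weil divisors containing a big divisor and $a=-K_Y$.

Let $\MC\subset\Lambda_\R$ be the interior of the cone generated by the $d$ with $S_d\neq0$. We write $d\succ e$ if $d-e\in\MC$. We constantly use the standard fact about semigroups that $S_{d_q}\neq0$ for $q\gg0$ whenever $d_q/q$ converges to a point of $\MC$.

\begin{definition}
A \emph{wall} consists of a linear form $\alpha$ on $\Lambda_\R$ and a point $y\in\ker\alpha$ such that $\alpha(a)>0$, $\alpha>0$ on $\MC$, and $d+my\in\MC$ for $m\gg0$ whenever $\alpha(d)>0$.
\end{definition}

By Dirichlet's theorem there are $y_\nu\in\Lambda$ and integers $m_\nu\to\infty$ with $y_\nu-m_\nu y\to0$. Then
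\begin{equation}\label{e-far}
\alpha(y_\nu)\to0,\qquad d+y_\nu\succ e\ \text{ for }\nu\gg0\text{ if }\alpha(d)>\alpha(e).
\end{equation}

\subsection{Elementary extensions}
\begin{definition}\label{d-el}
An extension $K/B$ of function fields is \emph{elementary} if $K=B(F)$ for a smooth projective geometrically integral $B$-variety $F$ of positive dimension with the following properties.
\begin{enumerate}
\item $F_{\overline B}$ contains a very free rational curve.
\item Some prime-to-$p$ multiple of the generic point in $\CH_0(F_K)$ comes from $\CH_0(F)$.
\item Let $U$ be a smooth variety over an algebraically closed field, whose function field contains $B$. After removing a subset of codimension two from $U$, the base change of $F$ extends to a projective morphism $\mathcal F\to U$ of smooth varieties which is log smooth for some snc divisors on $\mathcal F$ and $U$.
\end{enumerate}
\end{definition}

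\section{Fibrations with bounded fibres}\label{s-bdd}

In this section $S$ is a trace algebra with a wall, and $n=\dim K$.

\subsection{Jets at the generic point}
Let $(\MO,\fm)$ be the localisation of $K\otimes_kK$ at the diagonal. It is regular of dimension $n$, and it is a $K$-algebra through the first factor. Let $\ord$ be the $\fm$-adic order, and put $S_d^K=K\otimes S_d\subset\MO$. Nonzero elements of $S_d$ are units of $\MO$. For $t>0$ define the ideal
\[\fb_t=\big(s\ :\ s\in S_d^K\text{ and }\ord(s)>t\alpha(d)\text{ for some }d\big)\subset\fm.\]

We can bring elements to a \emph{common degree} as follows. Take finitely many $s_i\in S^K_{d_i}$ and integers $o_i>t\alpha(d_i)$. By the definition of a wall, there is a rational $z\in\MC$ with $\alpha(z)<1/t$ and $z\succ d_i/o_i$ for all $i$. For sufficiently divisible $o$, the space $S^K_{oz}$ contains unit multiples of all the $s_i^{o/o_i}$.

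\begin{lem}\label{l-jets}
Let $x_1,\dots,x_r\in S^K_{d_1}$ be part of a regular system of parameters, where $r\geq0$, and put $I=(x_1,\dots,x_r)$. Suppose that $\fb_t+I$ is $\fm$-primary. Then there is $z\in\MC$ with $\alpha(z)<1/t$ such that $S_d^K\to\MO/(I+\fm^{j+1})$ is surjective whenever $d+a\succ(n+j)z+rd_1$.
\end{lem}

\begin{proof}
Passing to a common degree, we find $z$, $o$ and an ideal $J\subset\fm^o$, generated by elements of $S^K_{oz}$, with $I+J$ primary to $\fm$. Some $S^K_{d'}$ surjects onto $\MO/(I+J)$. Filtering by powers of $J$, we see that $S^K_{d'+moz}$ surjects onto $\MO/(I+\fm^{mo})$ for all $m$. Hence, for $q\gg0$, the space $S^K_e$ with $e=q(d+a)-a-r(q-1)d_1$ surjects onto $\MO/(I+\fm^{(n+j)q})$.

Extend the first factor to $\overline K$. The map $s\mapsto\psi_q((x_1\cdots x_r)^{q-1}s)$ is then a surjection of the local ring onto itself. It sends $I$ into $I$, and it sends $\fm^{(n+j)q}\subset(\fm^{j+1})^{[q]}$ into $\fm^{j+1}$. It also sends $\overline K\otimes S_e$ into $\overline K\otimes S_d$, and the lemma follows.
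\end{proof}

We say that $S_d$ \emph{separates $1$-jets} if $S_d^K\to\MO/\fm^2$ is onto. Equivalently, $S_d$ contains $s_0,s_0x_1,\dots,s_0x_n$, where $s_0\neq0$ and $x$ is a separating basis of $K$. The wall is \emph{thin} if some $\fb_t$ is not $\fm$-primary. Since $\fb_t=\fm$ for small $t$, we always rescale a thin wall so that $\fb_t$ is $\fm$-primary for $t<1$ but not for $t>1$.

\begin{lem}\label{l-thin}
\begin{enumerate}
\item If the wall is not thin, then some $S_d$ with $\alpha(d)=0$ separates $1$-jets.
\item If it is thin, then $\alpha(a)\leq n+1$. Moreover there is $z_0\in\MC$, with $\alpha(z_0)$ bounded in terms of $n$, such that the ratios of elements of $S_d$ generate $K$ whenever $d\succ z_0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $d\in\Lambda$ satisfy $\alpha(d+a)>0$. By Lemma \ref{l-jets} and \eqref{e-far}, $S_{d+y_\nu}$ separates $1$-jets for $\nu\gg0$, so $\alpha(d)\geq0$. It follows that $\alpha(\Lambda)=\Z\alpha(a)$. Hence $\alpha(y_\nu)=0$ for $\nu\gg0$, and $y_\nu$ is the required degree.

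(2) If $\alpha(a)>n+1$, then $S_{y_\nu}$ separates $1$-jets for $\nu\gg0$ by Lemma \ref{l-jets}. This gives $\fb_t=\fm$ for all $t$, a contradiction. Using points $ja+y_\nu$, we now find $d_0$ with $\alpha(d_0)\leq4(n+1)$ such that $S_{d_0}$ contains $s_0,s_0x_1,\dots,s_0x_n$ as above.

Some $S_{d'}$ contains a basis of $K$ over $k(x)$. So if $d+a\succ nd_0$, then $S_{q(d+a)-a}$ spans $K$ over $k(x)^q$ for $q\gg0$. Applying $\psi_q$, we see that $S_d$ spans $K$ over $k(x)$. Therefore the ratios of elements of $S_{d+d_0}$ generate $K$. Take $z_0\in\MC$ with $z_0\succ(n+1)d_0-a$ and $\alpha(z_0)\leq4(n+1)^2$.
\end{proof}

\subsection{Bounded families}\label{ss-ultra}
To prove a statement for $p>p_0(n)$, we take a sequence of counterexamples with $p\to\infty$ and a non-principal ultrafilter on the index set. We omit the index, and assertions are meant for almost all indices. A \emph{constant}, such as $C$, is independent of the index. A number is \emph{bounded} if its absolute value is at most a constant. Limits in $q$ and $\nu$ are taken for each index separately.

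Let $B$ be a sequence of fields. A sequence of geometrically integral projective $B$-varieties of bounded degree and embedding dimension comes from one variety over the ultraproduct $\mathbb B$, which has characteristic $0$ (see \cite{DS84}). Any construction on that variety which involves finitely many equations descends to almost all indices. We call the resulting models, divisors and functions \emph{bounded}.

Let $F$ be a smooth bounded model with a bounded very ample divisor $A_0$. For $g\in B(F)^\times$, let $\hgt_F(g)$ be the degree of the divisor of poles of $g$. We use three standard facts.
\begin{itemize}
\item The heights on two bounded models agree up to a constant factor.
\item A function of bounded height is bounded.
\item For an effective $\Q$-divisor $\Theta$ on $F$, all multiplicities of $\Theta$ are at most $\deg\Theta$, and $(\deg\Theta)A_0-\Theta$ is nef. The latter is seen by generic projection.
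\end{itemize}

\emph{Up to and including Theorem \ref{t-bdd}, we consider a sequence of trace algebras with thin walls, with $n$ constant and $p\to\infty$.} By Lemma \ref{l-thin}(2) and \eqref{e-far}, finitely many points on which $\alpha$ is bounded are always $\prec$ some lattice point on which $\alpha$ is bounded.

\subsection{Construction of the fibration}
\begin{prop}\label{p-fib}
There is a subfield $B\supset k$, with $K/B$ regular of transcendence degree $r\geq1$, such that:
\begin{enumerate}
\item $\dim_BBS_d\leq C(\alpha(d)+1)^r$ whenever $S_d\neq0$;
\item there is $z_1\in\MC$, with $\alpha(z_1)$ tending to $0$ along the sequence, with the following property. If $d_q/q\to d\succ z_1$, then for $q\gg0$ there is $g_q\in K^\times$ with $Bg_q\subset B^qS_{d_q}$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a constant integer $t\geq2$ for which $r=\dim\MO/\fb_t\geq1$ is as large as possible. There is then an integer $T$, with $2t\leq T<p$ and $T\to\infty$, such that $\dim\MO/\fb_T=r$. Let $\fz\supset\fb_t$ be a prime with $\dim\MO/\fz=r$. It is minimal over both $\fb_t$ and $\fb_T$. Let $\kappa$ be its residue field, and let $\gamma(d)$ be the $K$-dimension of the image of $S_d^K$ in $\kappa$. By the definition of $\fb_t$, the number $\gamma(d)$ is bounded if $\alpha(d)$ is.

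\smallskip\noindent\textbf{Step 1: differentiation.}
The Hasse derivatives $\partial^{(I)}$ of the first factor act on $\MO$ and preserve each $S_d^K$. Consider the ring homomorphism
\[\mathcal T\colon\MO_\fz\to\kappa[[Y_1,\dots,Y_n]],\qquad s\mapsto\sum_I\overline{\partial^{(I)}s}\,Y^I,\]
and let $o(s)$ be the order of $\mathcal T(s)$. The same expansion modulo $\fm$ computes $\ord$. Moreover, for $s\in S_d^K$ we have $\partial^{(I)}s\in\fb_t$ if $|I|<\ord(s)-t\alpha(d)$. Therefore
\begin{equation}\label{e-ord}
\ord(s)-t\alpha(d)\leq o(s)\leq\ord(s)\qquad(s\in S_d^K).
\end{equation}

Fix $d_1\succ z_0$ with $\alpha(d_1)$ bounded. For general $x_1,\dots,x_r\in S^K_{d_1}\cap\fm$, the ideal $\fb_T+(x_1,\dots,x_r)$ is $\fm$-primary. Lemma \ref{l-jets} gives $d_2$, with $\alpha(d_2)$ bounded, such that the image of $S^K_{d_2}$ in $\MO/\fm^T$ has dimension at least $\binom{T-1+n-r}{n-r}$.

Let $N$ be the $\kappa$-span of the linear terms of $\mathcal T(s)$ for $s\in S^K_{d_2}\cap\fz$. Its dimension $\rho$ is at most $n-r$. Let $s\in S^K_{d_2}$ have $o(s)=i$ with $0<i<p$. All partial derivatives of order $i-1$ of the initial form of $\mathcal T(s)$ lie in $N$, so this form lies in $\operatorname{Sym}^iN$. It is thus determined by $\binom{i+\rho-1}{i}$ fixed coefficients, each lying in the image of $S^K_{d_2}$ in $\kappa$. Summing over $i<T$ and using \eqref{e-ord}, we get
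\[\binom{T-1+n-r}{n-r}\leq\gamma(d_2)\binom{T-1+\rho}{\rho}.\]
Since $T\to\infty$, we have $\rho=n-r$. Hence $S^K_{d_2}$ contains a regular system of parameters $f_1,\dots,f_\rho$ of $\MO_\fz$, and $o$ is the $\fz$-adic order on $\MO_\fz$.

\smallskip\noindent\textbf{Step 2: growth.}
Put $j=\lceil\alpha(d)\rceil+1$ and pick $0\neq s_2\in S_{d_2}$. Consider the products $f^Is_2^{j-|I|}s$, where $|I|\leq j$ and $s$ runs through $\gamma(d)$ elements of $S^K_d$ which are independent in $\kappa$. They lie in $S^K_{d+jd_2}$, and every nontrivial $K$-linear combination of them has $o\leq j$. By \eqref{e-ord}, it has $\ord\leq Cj$. Thus $\gamma(d)\binom{j+\rho}{\rho}\leq C'j^n$, and so $\gamma(d)\leq C''(\alpha(d)+1)^r$.

In particular, $S^K_{d_1}$ defines a projective model of $\kappa/K$ of bounded degree. This degree is less than $p$, so $\kappa/K$ is separable.

\smallskip\noindent\textbf{Step 3: the field $B$.}
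Let $U$ be an affine model of $K$, and let $V\subset U_K$ be the subvariety defined by $\fz$. The two factors give embeddings $\xi,\xi'\colon K\to\Omega:=\overline\kappa$, which we also view as points of $U_\Omega$. Base change along them gives reduced subschemes $V_\xi,V_{\xi'}\subset U_\Omega$ of pure dimension $r$. Exactly one component $V^0$ of $V_\xi$ contains $\xi'$. Every component of $V_{\xi'}$ contains $\xi'$, because $V$ is irreducible and contains the diagonal $K$-point.

Near $\xi'$, the variety $V^0$ is the zero set of finitely many functions $s(\xi,-)$, where $s\in S^K_d$ and $\ord(s)>T\alpha(d)$. By \eqref{e-ord}, such a function vanishes at $\xi'$ to order greater than $t\alpha(d)$. It is therefore an $\Omega$-linear combination of functions $s'(\xi',-)$ with $s'\in\fb_t\cap S_d^K$, and it vanishes on $V_{\xi'}$. Hence $V_{\xi'}=V^0$. So $V$ is geometrically integral and $V_\xi=V_{\xi'}$.

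Let $B\subset K$ be generated over $k$ by the coefficients of a reduced Gr\"obner basis of the ideal of $V$. Then $\xi=\xi'$ on $B$. Consequently the ideal of $V$ contains the kernel of $B\otimes k[U]\to K$, and it is generated by that kernel since $\fz\subset\fm$. Thus $K/B$ is regular of transcendence degree $r$, and $\MO/\fz$ is a localisation of $K\otimes_BK$. In particular $\gamma(d)=\dim_BBS_d$, which proves (1).

\smallskip\noindent\textbf{Step 4: proof of (2).}
Bring generators of $\fb_T$ to a common degree, using the orders $o(s)$. By \eqref{e-ord}, we obtain $z\in\MC$ with $\alpha(z)<1/(T-t)$, and elements of some $S^K_{lz}$ which generate a $\fz$-primary ideal $J\subset\fz^l\MO_\fz$. Take a longest product of these elements which is not in $\fz^{[q]}\MO_\fz$. It has at most $nq/l$ factors, and it is killed by $J$ modulo $\fz^{[q]}$. Multiplying by a monomial in the $f_i$, of degree bounded independently of $q$, gives a generator of the socle of $\MO_\fz/\fz^{[q]}$. Put $z_1=nz$. For $q\gg0$, a unit multiple $P$ of this generator lies in $S^K_{d_q}$.

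Let $b_1,\dots,b_\rho$ be a separating basis of $B$. The ring $K\otimes_{B^q}K$ is filtered by copies of the domain $K\otimes_BK$, so it embeds in its localisation $\MO_\fz/\fz^{[q]}$. In it, the annihilator of $\fz$ is generated by
\[\prod_i(b_i\otimes1-1\otimes b_i)^{q-1}=\sum_{0\leq I\leq q-1}b^{q-1-I}\otimes b^I.\]
If $(e_j)$ is a $B$-basis of $K$, we can therefore write $P=\sum e_jb^{q-1-I}\otimes b^Iv_j$, with some $v_j\neq0$. The $e_jb^{q-1-I}$ form a $B^q$-basis of $K$, so $b^Iv_j\in B^qS_{d_q}$ for all $I$. Take $g_q=v_j$.
\end{proof}

Put $z_2=z_1/\alpha(z_1)$. From now on $d_1$ is a lattice point with $d_1\succ z_0$, $d_1\succ z_2$ and $\alpha(d_1)$ bounded. The space $BS_{d_1}$ defines a model of $K/B$ of bounded degree. For every smooth bounded model $(F,A_0)$, there are $g_0\in K^\times$ and a constant $l$ with $g_0H^0(F,A_0)\subset BS_{ld_1}$. We claim that
\begin{equation}\label{e-ht}
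\hgt_F(s/s')\leq C\alpha(d)\qquad\text{for all nonzero }s,s'\in BS_d.
\end{equation}
Indeed, put $j=\lceil\alpha(d)\rceil+1$. The birational system $\langle s,s'\rangle H^0(F,A_0)^j$ has an image of degree at least $j^{r-1}\hgt_F(s/s')$. By Proposition \ref{p-fib}(1), this degree is at most $Cj^r$. Applying this to the powers of $s$ and $s'$ gives \eqref{e-ht}. In particular $S_0\subset B$.

\subsection{The fibres are uniruled}
On a smooth bounded model $F$ we put $K_F=\dv\sigma$. A divisor $A$ on $F$ \emph{fits in degree} $d\in\Lambda$ if $H^0(F,jA)\subset BS_{jd}$ for all $j\gg0$. Smaller divisors then fit as well.

\begin{lem}\label{l-step}
Let $N$ be a constant, $e\in\Lambda$ and $0\neq w\in BS_{Ne}$. Put $\Gamma=\frac1N\dv w$ and $D=-\lfloor\Gamma\rfloor$, and assume that $\{\Gamma\}$ has snc support. Let $A$ be a divisor of bounded degree with $A-(r+2)A_0$ very ample. If $A$ fits in a degree $d\succ z_2$ with $\alpha(d)$ bounded, then $A+K_F+D$ fits in degree $d+e-a$.
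\end{lem}

\begin{proof}
Let $\varepsilon>0$ be a small constant. For $q\gg0$, put $m=\lceil\varepsilon q\rceil$, write $q=Nq_1+q_2$ with $0\leq q_2<N$, and put $d_q=md+q_2e-a$. Since $\varepsilon d\succ z_1$, Proposition \ref{p-fib}(2) provides $g_q$. For
\[G=(q-m)A-\dv(g_qw^{q_1})\]
we have $H^0(F,G)\subset B^qS_{q(d+e)-a}$. Hence $\psi_qH^0(F,G)\subset BS_{d+e-a}$.

Fix $0\neq v\in H^0(F,A)$. Then $K_F+q(A+D)-G=q\{\Gamma\}+\Theta$, where
\[\Theta=m(A+\dv v)+\dv(g_q/v^m)+K_F-q_2\Gamma.\]
The degrees $d_q$ of $g_q$ and $md$ of $v^m$ differ by one of finitely many vectors. So \eqref{e-ht} shows that the positive part $\Theta^+$ has degree at most $C\varepsilon q$ for $q\gg0$, with $C$ independent of $\varepsilon$. Put
\[\Xi=\lceil q\{\Gamma\}+\Theta^+\rceil,\qquad G'=K_F+q(A+D)-\Xi\leq G.\]

At any point, an equation of $\Xi$ is a monomial with exponents at most $q-q/N$, times a function of multiplicity at most $2C\varepsilon q<q/N$. It does not lie in the $q$-th Frobenius power of the maximal ideal. Hence
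\[\psi_q\colon\mathrm{Fr}_{q*}\MO_F(G'-qA_0)\to\MO_F(K_F+A+D-A_0)\]
is surjective. For $0\leq i\leq r$, the divisor $G'-q(i+1)A_0$ is numerically the sum of $K_F+\frac q2A_0$ and a nef divisor, because $\Xi-q\{\Gamma\}$ is effective of degree at most $q/2$. By Fujita vanishing, the source of this map is $0$-regular for $q\gg0$, hence globally generated.

Thus $V=\psi_qH^0(F,G'-qA_0)$ generates the target. The system $V\cdot H^0(F,A_0)\subset\psi_qH^0(F,G')$ is then a very ample subsystem of $|K_F+A+D|$, so its high powers are complete.
\end{proof}

\begin{prop}\label{p-uni}
The variety over $\mathbb B$ defined by a smooth bounded model $F_0$ of $K/B$ is uniruled.
\end{prop}

\begin{proof}
Otherwise its canonical divisor is pseudo-effective \cite{BDPP13}. Let $C_0$ be the constant of \eqref{e-ht} for $F_0$. Choose $A_0\geq0$ on $F_0$, and $g_0$, $l$ as above.

Fix a constant $\delta>0$ and a constant integer $N\geq2$ with $N\delta>\alpha(ld_1+z_0)$. Put $e=\lceil\delta/\alpha(a)\rceil a+y_\nu$. For $\nu\gg0$ we have
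\begin{equation}\label{e-e}
\alpha(e-a)<\delta,\quad Ne-ld_1\succ z_0,\quad d_1+i(e-a)\succ z_2\ \ (0\leq i\leq p).
\end{equation}
Pick $0\neq w_0\in g_0S_{Ne-ld_1}\subset BS_{Ne}$. There are nonzero $s\in S_{d'}$ and $s'\in S_{d'+e}$ with $\alpha(d')$ bounded. By \eqref{e-ht}, the function $w_0(s/s')^N$ is bounded. Let $F\to F_0$ be a bounded log resolution of its divisor and of $A_0$. Put $w=w_0v\in BS_{Ne}$ for a general $v\in H^0(F_0,A_0)$.

Define $\Gamma$ and $D$ as in Lemma \ref{l-step}. Then $\{\Gamma\}$ is bounded, has snc support and is big in characteristic $0$. Also $D$ is linearly equivalent to a bounded divisor, and $ND\sim N\{\Gamma\}$.

We now work in characteristic $0$. The pair $(F,\frac12\{\Gamma\})$ is $\frac12$-lc and of log general type, so it has a minimal model \cite{BCHM10}. There $M=2K_F+D$ is a nef and big integral divisor, and $M-K_F$ is pseudo-effective. For such a divisor on a $\frac12$-lc variety, \cite[Theorem 1.1]{Bir23} states that $|mM|$ is birational for some $m$ depending only on the dimension. So there is a nonconstant bounded function $g$ which is a ratio of sections of $m(2K_F+D)$.

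Replace $F$ by a higher bounded log resolution on which $g$ is a morphism, and let $P$ be the divisor of poles of $g$. The new $K_F+D$ is at least the pull-back of the old one, since $(F,\{\Gamma\})$ was klt. Hence $2Nm(K_F+D)-NP$ is linearly equivalent to an effective divisor. This relation descends to characteristic $p$.

Choose a sufficiently ample bounded $A$ on $F$, so that every $A+i(K_F+D)$ with $0\leq i\leq2Nm$ satisfies the ampleness condition of Lemma \ref{l-step}. Up to linear equivalence, $A$ fits in a degree $d$ which is a constant multiple of $d_1$. By \eqref{e-e} we can apply the lemma $2Nm$ times. We find that a divisor linearly equivalent to $A+NP$ fits in degree $d+2Nm(e-a)$.

Since $P$ is base point free, this can be repeated any constant number $j$ of times. Then \eqref{e-ht} gives
\[jN\leq\hgt_{F_0}(g^{jN})\leq C_0\big(\alpha(d)+2jNm\delta\big).\]
This is absurd if $2C_0m\delta<1$ and $j$ is large.
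\end{proof}

\begin{thm}\label{t-bdd}
There is a subfield $B\supset S_0$ such that $K/B$ is elementary. The variety $F$ of Definition \ref{d-el} can be taken to be bounded, with $\hgt_F(s/s')\leq C\alpha(d)$ for all nonzero $s,s'\in S_d$.
\end{thm}

\begin{proof}
By Proposition \ref{p-uni}, the maximal rationally connected fibration of the variety over $\mathbb B$ has positive-dimensional fibres. Descend it, replace $B$ by the function field of its base, and let $F$ be a smooth projective generic fibre. Restriction to $F$ multiplies heights by at most a constant, so the inequality follows from \eqref{e-ht}.

In characteristic $0$, the variety $F$ is a base change of the generic fibre of a morphism $\mathcal Y\to\mathcal H$ of projective $\Q$-varieties. By \cite[Theorem 1.1]{ADK13}, after birational modifications this is a toroidal morphism of snc pairs. It is then log smooth over some $\Z[1/N]$. Properties (1) and (2) of Definition \ref{d-el} hold in characteristic $0$ \cite[IV.3]{Kol96}, \cite{BS83}, and they descend.

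For (3), remove a subset of codimension two from $U$, so that $U\to\mathcal H$ is a morphism and the reduced preimage of the boundary is smooth. Then take the saturated base change of $\mathcal Y$ and a projective toroidal resolution \cite{Kat94}.
\end{proof}

\begin{cor}\label{c-npsef}
Let $E$ be a normal projective variety of positive dimension over a function field $k_0$, and suppose that $\dim k_0(E)\leq n$ and $p>p_0(n)$. If $K_E$ is not pseudo-effective, then $k_0(E)$ is an elementary extension of a field containing $k_0$.
\end{cor}

\begin{proof}
Put $S_{(i,j)}=H^0(E,-iK_E+jH)$ with $H$ ample, and $a=(1,0)$. Then $-a\notin\overline\MC$, so some side of the plane cone $\MC$ gives a wall. A divisor whose sections separate $1$-jets is big, so its degree lies in $\MC$. By Lemma \ref{l-thin}(1) the wall is thin. Hence Theorem \ref{t-bdd} rules out a sequence of counterexamples with $p\to\infty$.
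\end{proof}

\section{Maps to varieties with pseudo-effective canonical class}\label{s-psef}

Let $k_0\subset L\subset K$ be function fields, with $L$ transcendental over $k_0$, $K/L$ separable and $\dim K\leq n$. The goal of this section is the following result.

\begin{thm}\label{t-psef}
Suppose that $K=k_0(X)$, where $(X,\Delta)$ is a projective klt pair over $k_0$ and $-(K_X+\Delta)$ is nef and big. Assume $p>p_0(n)$, and assume $(\mathrm R_m)$ for $m=\dim K-\dim L$. Then some normal projective model of $L/k_0$ has a canonical divisor which is not pseudo-effective.
\end{thm}

\emph{Throughout the section we assume, to the contrary, that all these canonical divisors are pseudo-effective.}

A divisorial valuation $u$ of $K$ is \emph{separable} if it is trivial on $L$ and $\kappa(u)/L$ is separable. A \emph{trace algebra over $L$} is a trace algebra with $k_0\subset S_0$, together with an element $h\in\Lambda$, such that $1\in S_h$ and
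\begin{equation}\label{e-Psi}
\tau_q\Psi_q(S_{qd-a+jh})\subset S_{q(d-a)+(j+j_q)h}\qquad(d\in\Lambda,\ j\in\Z)
\end{equation}
for some $\tau_q\in L^\times$ and some integers $j_q$ with $j_q/q\to0$.

\subsection{Separable fixed divisors}
\begin{prop}\label{p-sep}
Let $p>p_0(n)$, and let $S$ be a trace algebra over $L$ with a wall such that $\alpha(h)>0$. Then there are a separable valuation $u$ and $\varepsilon>0$ with the following property. There are rational $d\in\MC$, with $\alpha(d)$ arbitrarily small, such that $u(w/w')\geq\varepsilon N$ for some $N>0$ and some nonzero $w\in S_{Nd}$, $w'\in S_{N(d+h)}$.
\end{prop}

\begin{proof}
We consider a sequence as in Subsection \ref{ss-ultra}.

\smallskip\noindent\textbf{Step 1: the wall is thin.}
Otherwise some $S_{d_0}$ with $\alpha(d_0)=0$ contains $s_0,s_0x_1,\dots$ with $x$ a separating basis. Choose $t$ with $\alpha(th)=\alpha(a)/2$. For $\nu\gg0$ and then $q\gg0$, there is a nonzero $s$ of degree $q(y_\nu-nd_0)-a+\lfloor tq\rfloor h$. Some $\Psi_q(s_0^{nq}x^Is)$ with $0\leq I\leq q-1$ is nonzero. By \eqref{e-Psi}, $y_\nu-a+th\in\overline\MC$. But $\alpha$ is negative at this point for $\nu\gg0$.

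So Theorem \ref{t-bdd} applies. Let $B$ and $F$ be as there.

\smallskip\noindent\textbf{Step 2: $L\subset B$.}
Let $M$ be the function field of a component of the space of very free curves on $F$. Evaluation makes $M(t)$ a separable extension of $K$, hence of $L$. These curves join general pairs of points, so it suffices to show that $L\subset M$.

Suppose not. Replacing $t$ by a $p$-power of $t$, we may assume that $L\subset M(t)$ is separable and that $\partial/\partial t$ does not vanish on $L$. Let $E$ be a model of $L/k_0$ adapted to $\PP^1_M$. We get a dominant morphism $\varphi\colon\PP^1_M\to E$ with image in the regular locus. Pulling back top forms and projecting gives a nonzero map
\[\varphi^*\MO_E(K_E)\to\Omega^1_{\PP^1_M/M}\otimes_M\Omega_{M/k}^{\dim L-1}.\]
So $\deg\varphi^*K_E\leq-2$. Effective divisors pull back to effective divisors, so $K_E$ is not pseudo-effective, a contradiction.

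\smallskip\noindent\textbf{Step 3: a fixed divisor.}
For a prime divisor $u$ of $F$ and rational $d\in\MC$, put
\[\phi_u(d)=\inf\{u(s)/N: N>0,\ 0\neq s\in S_{Nd}\}.\]
This is finite by the height bound. It extends to a continuous, convex and homogeneous function on $\MC$. If $d_q/q\to d\in\MC$, then the least value of $u/q$ on $S_{d_q}$ tends to $\phi_u(d)$. Since $1\in S_h$, the function $\phi_u$ is non-increasing in the direction $h$.

For each $d$, only finitely many $\phi_u(d)$ are positive. So $\beta(d)=-\sum_u\phi_u(d)\deg u$ is well defined and concave. For rational $d$ and $0\neq s\in S_{Nd}$, we have
\[\beta(d)=\sum_u\big(u(s)/N-\phi_u(d)\big)\deg u.\]
Comparing powers of $s$ with general elements of the same degree, the height bound gives $0<\beta(d)\leq C\alpha(d)$. By concavity this holds on all of $\MC$.

Thus $\beta(y+th)$ is positive for $t>0$ and tends to $0$ with $t$. Hence, for some $u$, \emph{the function $t\mapsto\phi_u(y+th)$ is not constant on $t>0$.} It is convex and non-increasing. So there is $\varepsilon>0$ such that $\phi_u(d)-\phi_u(d+h)>\varepsilon$ for $d=y+th$ with $t$ small, and for nearby rational $d$. It remains to show that $u$ is separable.

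If $\deg u<p$, then $\kappa(u)/B$ is separable. So is $B/L$, and we are done.

\smallskip\noindent\textbf{Step 4: the case $\deg u\geq p$ does not occur.}
In this case $u$ is not a component of any bounded divisor. So, when $\alpha(d)$ is bounded, all nonzero elements of $S_d$ have the same order $\lambda(d)$ along $u$.

We may take $n=\dim K$. Choose $s_0,s_0x_1,\dots,s_0x_n\in S_{d_1}$ with $x$ a separating basis. The $x_i$ are bounded functions. The coordinate derivations of $B$ act on its ultraproduct, so $dx_1\wedge\dots\wedge dx_n$ also has a bounded divisor. Hence the $x_i$ are \'etale coordinates at $u$, and the $x^I$ with $0\leq I\leq q-1$ generate $\MO_u$ over $\MO_u^q$. Write $\sigma=\theta\,dx$ and $\mu=nu(s_0)-u(\theta)$.

Let $c\in\Lambda$ satisfy $c\succ d_1+z_0$, with $\alpha(c)$ bounded, and put $c'=c+nd_1-a$. We claim that
\begin{equation}\label{e-lam}
\lambda(c')=\lambda(c)+\mu,\qquad\phi_u(c)=\lambda(c).
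\end{equation}
Given $0\neq w\in S_{Nc}$, there are $s_q\in S_{qc-a}$ with $u(s_q)/q\to u(w)/N$. The elements $\psi_q(s_0^{nq}x^Is_q)$ lie in $S_{c'}$. So \eqref{e-floor} gives
\[\lambda(c')=\lfloor u(w)/N\rfloor+\mu\qquad\text{if }u(w)/N\notin\Z.\]
A polynomial in $x$ which vanishes along $u$ yields $w$ with $u(w)/N>\lambda(c)$. Multiplying by a power of an element of $S_c$, we can make $u(w)/N<\lambda(c)+1$. This proves the first equality. An element with $u(w)/N<\lambda(c)$ would in the same way give $\lambda(c')=\lambda(c)+\mu-1$. This proves the second.

Now take $c=ja+y_\nu$, with $\alpha(ja)$ bounded but greater than $\alpha(d_1+z_0+a)$. For all $\nu\gg0$, the claim applies to both $c$ and $c'$.

The ring $\MO_u$ is essentially smooth over $L$. So $\MO_u\otimes_LL^{\rm perf}$ is a discrete valuation ring, say of ramification index $\iota$, and $dx/dz$ generates its top forms. Choose $t>0$ so small that $c-th$ and $c'-th$ lie in $\MC$ and $\phi_u(c-th)<\lambda(c)+1/\iota$. Choose $s_q$ of degree $qc-a-\lceil tq\rceil h$ with $u(s_q)/q\to\phi_u(c-th)$. Applying \eqref{e-floor} over $L^{\rm perf}$, we get for $q\gg0$
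\[\min_Iu\big(\Psi_q(s_0^{nq}x^Is_q)\big)\leq q(\lambda(c)+\mu)=q\,\phi_u(c').\]
By \eqref{e-Psi}, it follows that $\phi_u(c'-th)\leq\phi_u(c')$.

Convexity and monotonicity now force $\phi_u$ to be constant on $c'+\R_{\geq0}h$. Dividing by $m_\nu$ and letting $\nu\to\infty$, we find that $\phi_u$ is constant on $y+\R_{>0}h$. This contradicts the choice of $u$.
\end{proof}

\subsection{Restriction to log canonical places}
For nonzero finite-dimensional $k$-subspaces $W,W'\subset K$ and $N>0$, put
\[\Phi(u)=u(\sigma)+\tfrac1N\big(u(W')-u(W)\big).\]
By $(\mathrm R_m)$, there are a regular proper $L$-model $Y$ of $K$ and an snc divisor $\sum D_i$ on it, such that $W$ and $W'$ generate invertible sheaves whose divisors, like $\dv\sigma$, are supported on $\sum D_i$. An snc pair is log canonical, so
\begin{equation}\label{e-snc}
\Phi(u)\geq\sum_i\Phi(D_i)\,u(D_i)
\end{equation}
for every divisorial $u$ trivial on $L$.

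A regular $L$-variety is smooth at any point whose residue field is separable over $L$. So \emph{every $D_i$ through such a point is separable.} This applies to the centre of a separable valuation. Consequently, $\Phi\geq0$ on all separable valuations as soon as this holds for the separable $D_i$.

\begin{prop}\label{p-ind}
Assume $p>p_0(n)$ and $(\mathrm R_m)$, where $m=\dim K-\dim L$. Let $S$ be a trace algebra over $L$, and let $x\in\frac1N\Lambda$. Suppose that $W\subset S_{N(x+a)}$, that $W'\subset S_{Nx+jh}$ for some $j\in\Z$, and that $\Phi\geq0$ on all separable valuations. Then $x\in\overline\MC$.
\end{prop}

\begin{proof}
Take a counterexample with $m$ minimal. We first construct a wall. On the open cone $\MC+\R h$, put
\[\ell(v)=\inf\{t:v+th\in\MC\}.\]
Since $x\in\overline\MC+\R h$ but $x\notin\overline\MC$, we have $-h\notin\overline\MC$. So $\ell$ is finite, convex and homogeneous, and $\MC=\{\ell<0\}$. For small $v\in\MC$ we have $\ell(x+v)>0$. A convex function is the supremum of its tangents at points of differentiability. So there is such a point $y$ with $d\ell_y(x+v)>0$. Translating along $h$, we may assume $\ell(y)=0$.

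Put $\alpha=-d\ell_y$. Then $\alpha>0$ on $\MC$, $\alpha(h)=1$ and $\alpha(x)<0\leq\alpha(x+a)$. Together with differentiability at $y$, this shows that $(\alpha,y)$ is a wall.

Let $u_0$ and $\varepsilon$ be given by Proposition \ref{p-sep}. In particular $m\geq1$. Choose $d,w,w'$ as there, with
\[\alpha(x)+\alpha(d)\,\Phi(u_0)/\varepsilon<0.\]
Taking powers, we may use the same $N$ for $W,W',w,w'$. Choose $Y$ so that $\dv w$ and $\dv w'$ are also supported on $\sum D_i$.

Let $\lambda\geq0$ be the largest number such that $\Phi(u)-\frac\lambda Nu(w/w')\geq0$ for all separable $u=D_i$. The same inequality then holds for all separable $u$, so $\lambda\leq\Phi(u_0)/\varepsilon$. Thus $\lambda$ is rational, and equality holds for some separable component $G$ of $\sum D_i$. For sufficiently divisible $l$, replace $(x,N,W,W')$ by
\[(x+\lambda d,\ lN,\ W^lw^{\lambda l},\ W'^lw'^{\lambda l}).\]
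The hypotheses still hold, $\alpha(x)<0$, and now $\Phi(G)=0$.

Let $\pi$ be a uniformiser at $G$, put $b=G(\sigma)$, and equip $\kappa(G)$ with the residue of $\pi^{-b}\sigma$. For $(e,i)\in\Lambda\oplus\Z$, let $S^G_{(e,i)}$ be the image of $\pi^{-i}S_e\cap\MO_G$ in $\kappa(G)$. By \eqref{e-res}, this is a trace algebra with $a^G=(a,b)$. As $G$ is separable, it stays unramified over $L^{\rm perf}$. So \eqref{e-res} also applies to $\widetilde\psi_q$, and $S^G$ is a trace algebra over $L$ with $h^G=(h,0)$.

Let $W_G$ and $W'_G$ be the images in $\kappa(G)$ of $\pi^{-G(W)}W$ and $\pi^{-G(W')}W'$, and put $x^G=(x,G(W')/N)$. Since $\Phi(G)=0$, these spaces have degrees $N(x^G+a^G)$ and $Nx^G+j'h^G$ for some $j'$. By adjunction on $Y$, the associated function satisfies
\[\Phi_G(u)\geq\sum_{D_i\neq G}\Phi(D_i)\,u(D_i|_G).\]
If $u$ is a separable valuation of $\kappa(G)$, then every $D_i$ through its centre is separable, so $\Phi_G(u)\geq0$.

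By the minimality of $m$, the point $x^G$ lies in the closed cone of $S^G$. Projecting to $\Lambda_\R$ gives $x\in\overline\MC$, which contradicts $\alpha(x)<0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-psef}]
Let $E$ be a model of $L/k_0$ adapted to $X$, and let $H\geq0$ be a very ample divisor on $E$. Put $H_X=\sum u(H)\,u$, where $u$ runs over the prime divisors of $X$. This divisor is effective and nonzero. With $K_X=\dv\sigma$, put
\[S_{(i,j)}=H^0(X,-iK_X+jH_X),\qquad a=(1,0),\qquad h=(0,1).\]
This is a trace algebra.

We check \eqref{e-Psi}. Since $K_E$ is pseudo-effective, there are nonzero sections $\tau_q(dz)^{q-1}$ of $(q-1)K_E+j_qH$ with $j_q/q\to0$. The operator $\tau_q\Psi_q$ does not depend on the choice of $z$. At a prime divisor of $X$, we may therefore take $z$ to be \'etale coordinates at its centre on $E$. By $L$-linearity we may also cancel powers of a local equation of $H$. The required regularity then follows from \eqref{e-rel}.

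Write $-(K_X+\Delta)\sim_\Q A+P$, with $A$ ample and $P\geq tH_X$ for some rational $t>0$. For small rational $\varepsilon>0$, the divisor $A_\varepsilon=-(K_X+\Delta+\varepsilon P)$ is ample. Moreover, by $(\mathrm R_m)$, the pair $(X,\Delta+\varepsilon P)$ has positive log discrepancy at every divisorial valuation trivial on $L$.

For sufficiently divisible $N$, let $W\subset H^0(X,NA_\varepsilon)$ be a finite-dimensional $k$-subspace without base points. Put $W'=k$ and $x=-\varepsilon th$. Then $W\subset S_{N(x+a)}$, and $\Phi$ is the log discrepancy function of $(X,\Delta+\varepsilon P)$. Proposition \ref{p-ind} gives $-h\in\overline\MC$. This is impossible, because $H_X$ has positive degree against an ample divisor.
\end{proof}

\section{Applications}

In this section $f\colon X\to Z$ is as in Theorem \ref{t-main}.

\begin{thm}\label{t-tower}
There is a tower of elementary extensions
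\[k(Z)=K_0\subset K_1\subset\dots\subset K_s=k(X).\]
\end{thm}

\begin{proof}
Among the fields $L\supset k(Z)$ from which $k(X)$ is obtained by such a tower, choose one of least dimension. Then $k(X)/L$ is separable. If $L\neq k(Z)$, then $L$ is transcendental over $k(Z)$, because $f$ is a contraction. Apply Theorem \ref{t-psef} to the generic fibre of $f$. By Corollary \ref{c-npsef} the tower can then be extended downwards, a contradiction.
\end{proof}

\subsection{Separable rational connectedness}
We use the theorem of de Jong and Starr \cite{dJS03}: a smooth projective geometrically separably rationally connected variety over the function field of a curve over an algebraically closed field has a rational point.

\begin{proof}[Proof of Theorem \ref{t-main}]
The extension $k(X)/K_0$ is regular, so the generic fibre is geometrically integral. Extend scalars to $\overline{K_0}$. We show by induction that each $K_i$ has a smooth quasi-projective model containing a very free rational curve. This implies the theorem.

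Let $U$ be such a model of $K_{i-1}$. If $U$ is a point, use Definition \ref{d-el}(1). Otherwise, general very free curves avoid any given subset of codimension two \cite[II.3.7]{Kol96}. So we may assume that there is $\mathcal F\to U$ as in Definition \ref{d-el}(3). Take a general very free curve $\PP^1\to U$ which is positive enough to be transverse to the boundary.

The pull-back $\mathcal F_{\PP^1}$ is log smooth over $\PP^1$ and has free characteristic monoids, so it is a smooth variety. It has a section by \cite{dJS03}, and this section lies in the smooth locus of $\mathcal F_{\PP^1}\to\PP^1$. Attach very free curves in general fibres and smooth the resulting comb \cite[IV.6.10]{Kol96}, \cite[Section 2]{GHS03}. This gives a section along which the relative tangent bundle is ample. Its image in $\mathcal F$ is very free.
\end{proof}

\subsection{Vanishing for log Fano contractions}
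\begin{lem}\label{l-ch}
Let $Y$ be a proper $K_0$-variety. Every class in $\CH_0(Y_{k(X)})$ has a prime-to-$p$ multiple which comes from $\CH_0(Y)$.
\end{lem}

\begin{proof}
Write $K_i=K_{i-1}(F)$ as in Definition \ref{d-el}. The closure of a zero-cycle $\gamma$ on $Y_{K_i}$ is a correspondence from $F$ to $Y_{K_{i-1}}$. As $F$ is smooth and proper, it acts on $\CH_0$, compatibly with field extensions. It sends the generic point of $F$ to $\gamma$. By Definition \ref{d-el}(2), a prime-to-$p$ multiple of $\gamma$ comes from $\CH_0(Y_{K_{i-1}})$. Now descend along the tower.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-van}]
We recall a result of Chatzistamatiou and R\"ulling \cite[Section 3.1 and Proposition 3.2.2]{CR11}. Let $V$ and $V'$ be smooth $k$-varieties. A cycle of dimension $\dim V'$ on $V\times V'$, with support proper over $V'$, induces maps $H^i(V,\MO_V)\to H^i(V',\MO_{V'})$. This action respects composition and rational equivalence with such supports. It is zero if the support does not dominate $V'$.

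We may assume that $Z$ is affine, and we use only cycles supported on fibre products over $Z$. Let $Y$ be the generic fibre of $\widetilde X\to Z$. By Lemma \ref{l-ch}, there are an integer $N$ prime to $p$ and a zero-cycle $\zeta$ on $Y$ which is equivalent over $k(X)$ to $N$ times the generic point. In particular $\deg\zeta=N$.

The closure of $\zeta$ and the graph of $\widetilde X\dashrightarrow\widetilde Z$ induce maps
\[H^i(\widetilde X,\MO_{\widetilde X})\to H^i(\widetilde Z,\MO_{\widetilde Z})\to H^i(\widetilde X,\MO_{\widetilde X}).\]
Each of the two compositions of these correspondences agrees with $N$ times the diagonal over the generic point of its target. So both act as multiplication by $N$, and the two cohomology groups are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-app}]
(1) In the theorem of de Jong and Starr, the rational points are in fact Zariski dense \cite[IV.6.10]{Kol96}. Going up the tower of Theorem \ref{t-tower}, we see that every model of $K_i/K_0$ has a dense set of $K_0$-points.

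(2) Let $A$ be ample or trivial. By the proof of Theorem \ref{t-main}, there is a birational morphism $U\to X$ from a smooth variety which has very free curves through its general point. Consider a nonzero class in the kernel of the Frobenius map $H^1(X,A^{-1})\to H^1(X,A^{-p})$. It gives a nonzero section of $(\mathrm{Fr}_*\MO_X/\MO_X)\otimes A^{-1}$. Since $X$ is normal, differentiating this section gives a nonzero map $A^p|_U\to\Omega^1_U$. This is impossible on a general very free curve, so Frobenius is injective.

If $A$ is ample and $\dim X\geq2$, then $H^1(X,A^{-q})=0$ for $q\gg0$, and the assertion follows.

If $A=\MO_X$, injectivity gives $H^1(X,\MO_X)=H^1_{\text{\'et}}(X,\Z/p)\otimes k$. Let $c\in H^1_{\text{\'et}}(X,\Z/p)$ and $K=k(X)$. Restriction of $c$ to closed points, followed by corestriction, defines a homomorphism $\CH_0(X_K)\to H^1(K,\Z/p)$. It vanishes on classes coming from $\CH_0(X)$. By Lemma \ref{l-ch}, it vanishes on the generic point. So $c$ is trivial over $K$, and $c=0$ because $X$ is normal.
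\end{proof}

\begin{thebibliography}{BCHM10}
\bibitem[ADK13]{ADK13} D. Abramovich, J. Denef, K. Karu, \emph{Weak toroidalization over non-closed fields}, Manuscripta Math. 142 (2013).
\bibitem[AI20]{AI20} F. Ambro, A. Ito, \emph{Successive minima of line bundles}, Adv. Math. 365 (2020).
\bibitem[Ber20]{Ber20} F. Bernasconi, \emph{A vanishing theorem for threefolds in characteristic $p>5$ and applications}, arXiv preprint (2020).
\bibitem[BK23]{BK23} F. Bernasconi, J. Koll\'ar, \emph{Vanishing theorems for threefolds in characteristic $p>5$}, Int. Math. Res. Not. (2023).
\bibitem[BT22]{BT22} F. Bernasconi, H. Tanaka, \emph{On del Pezzo fibrations in positive characteristic}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[BRS22]{BRS22} F. Binda, K. R\"ulling, S. Saito, \emph{On the cohomology of reciprocity sheaves}, Forum Math. Sigma 10 (2022).
\bibitem[Bir23]{Bir23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023).
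\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem[BS83]{BS83} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).
\bibitem[BDPP13]{BDPP13} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[CR11]{CR11} A. Chatzistamatiou, K. R\"ulling, \emph{Higher direct images of the structure sheaf in positive characteristic}, Algebra Number Theory 5 (2011).
\bibitem[CJS20]{CJS20} V. Cossart, U. Jannsen, S. Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270 (2020).
\bibitem[CP19]{CP19} V. Cossart, O. Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra 529 (2019).
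\bibitem[dJS03]{dJS03} A. J. de Jong, J. Starr, \emph{Every rationally connected variety over the function field of a curve has a rational point}, Amer. J. Math. 125 (2003).
\bibitem[DS84]{DS84} L. van den Dries, K. Schmidt, \emph{Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. Math. 76 (1984).
\bibitem[EKL95]{EKL95} L. Ein, O. K\"uchle, R. Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. 42 (1995).
\bibitem[Eji19]{Eji19} S. Ejiri, \emph{Positivity of anticanonical divisors and $F$-purity of fibers}, Algebra Number Theory 13 (2019).
\bibitem[GNT19]{GNT19} Y. Gongyo, Y. Nakamura, H. Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. 21 (2019).
\bibitem[GHS03]{GHS03} T. Graber, J. Harris, J. Starr, \emph{Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
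\bibitem[HM07]{HM07} C. Hacon, J. McKernan, \emph{On Shokurov's rational connectedness conjecture}, Duke Math. J. 138 (2007).
\bibitem[Jia26]{Jia26} X. Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.
\bibitem[JLR26]{JLR26} E. Jovinelly, B. Lehmann, E. Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.
\bibitem[Kat94]{Kat94} K. Kato, \emph{Toric singularities}, Amer. J. Math. 116 (1994).
\bibitem[Kee08]{Kee08} D. Keeler, \emph{Fujita's conjecture and Frobenius amplitude}, Amer. J. Math. 130 (2008).
\bibitem[Kol96]{Kol96} J. Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer (1996).
\bibitem[MS14]{MS14} M. Musta\c t\u a, K. Schwede, \emph{A Frobenius variant of Seshadri constants}, Math. Ann. 358 (2014).
\bibitem[Pat14]{Pat14} Zs. Patakfalvi, \emph{Semi-positivity in positive characteristics}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).
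\bibitem[PW22]{PW22} Zs. Patakfalvi, J. Waldron, \emph{Singularities of general fibers and the LMMP}, Amer. J. Math. 144 (2022).
\bibitem[Sho03]{Sho03} V. V. Shokurov, \emph{Prelimiting flips}, Proc. Steklov Inst. Math. 240 (2003).
\bibitem[Siu98]{Siu98} Y.-T. Siu, \emph{Invariance of plurigenera}, Invent. Math. 134 (1998).
\bibitem[WW26]{WW26} J. Waldron, J. Witaszek, \emph{An irregular smooth Fano fourfold in positive characteristic}, arXiv:2609.29924.
\bibitem[Zha06]{Zha06} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. 590 (2006).
\end{thebibliography}

\end{document}
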